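\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\title{Cover and blanket times of tree-indexed random walks\\ on finite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
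We consider an arbitrary finite reversible Markov chain, indexed by a critical Galton--Watson tree with $n$ vertices. We show that all its local times become comparable to their means when $n$ reaches the order of $M^2$, and not earlier. Here $M$ is the expected maximum of the bi-Laplacian Gaussian field of the chain, and the constants do not depend on the chain. This is a counterpart, for critical branching random walk, of the blanket time theorem of Ding, Lee and Peres.

On every vertex-transitive graph of bounded degree we show that $M^2$ is also the order of the cover time, and we compute this order both from the spectrum and from the volume growth. For general chains the cover time can be as small as $M$. The proofs use martingales and changes of measure, and no isomorphism theorem.
\end{abstract}

\section{Introduction}

This article determines, up to constant factors, how large a tree-indexed random walk must be to spread evenly over an arbitrary finite graph. It also determines how large the walk must be to cover an arbitrary vertex-transitive graph of bounded degree. Both answers are given by the maximum of one Gaussian field.

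We begin with the theory for ordinary random walks. Let $P$ be an irreducible transition matrix on a finite set $V$ with $|V|\geq2$, reversible with respect to a probability measure $\pi$. Let $0=\lambda_0<\lambda_1\leq\dots\leq\lambda_{|V|-1}\leq 2$ be the eigenvalues of $\Delta=I-P$, and let $(\psi_i)$ be corresponding real eigenfunctions, orthonormal in $L^2(\pi)$. Let $(g_i)$ be independent standard Gaussian variables. Ding, Lee and Peres \cite{DLP} proved that the expected cover time is comparable to the square of the expected maximum of the Gaussian free field $\sum_{i\geq1}g_i\psi_i/\sqrt{\lambda_i}$. They proved the same for the blanket time, at which every state has received a fixed fraction of its stationary share of visits. This confirmed a conjecture of Winkler and Zuckerman \cite{WZ}. Their lower bound rests on an exact identity in law between local times and the free field.

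We now let the chain branch. Fix an offspring distribution $\mu$ with mean one, span one and a finite exponential moment, with $\mu(1)<1$. Let $T$ be the Galton--Watson tree with this distribution, and let $T_n$ be $T$ conditioned to have $n$ vertices. We only consider $n$ with $\PP[|T|=n]>0$. Given a finite plane tree $t$, the $t$-indexed walk $S:t\to V$ places the root $o$ according to $\pi$. Each other vertex takes an independent $P$-step from the position of its parent. The local times are
\[
\ell_t(x)=\frac{|\{v\in t:S(v)=x\}|}{\pi(x)},\qquad x\in V,
\]
and each has mean $|t|$. We say that $t$ \emph{covers} $V$ if they are all positive. The trees $T_n$ cannot in general be coupled increasingly \cite{J}, so cover and blanket times are understood as thresholds in $n$.

The covering problem for this model was introduced by Zhu \cite{Z}, together with branching interlacements for general offspring distributions. He proved that the cover time of $(\Z/N\Z)^d$, $d\geq5$, is concentrated at $N^d\log N^d/\mathrm{BCap}(\{0\})$, where $\mathrm{BCap}$ is the branching capacity. Schapira \cite{S} obtained Gumbel fluctuations for the level at which branching interlacements cover a large finite subset of $\Z^d$, $d\geq5$. These results depend on the potential theory of the lattice, and we have found no result for general graphs in the literature. Covering by supercritical branching walks \cite{R,Zha} is a different problem.

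The field which replaces the free field is the \emph{bi-Laplacian field}
\[
\Phi=\sum_{i\geq1}\frac{g_i\psi_i}{\lambda_i},\qquad\text{and we put}\qquad M=\EE\max_{x\in V}\Phi(x).
\]
Levine, Murugan, Peres and Ugurcan \cite{LMPU} met this field in the divisible sandpile and found the order of $M$ on tori. Its covariance is the square of the Green operator. On $\Z^d$ this kernel is known to control branching capacity \cite{ASS}; see also \cite{BHJ} for logarithmic correlations in dimension four.

\begin{theorem}\label{thm-blanket}
For all $\delta,\epsilon\in(0,1)$ there are $c,C>0$, depending only on $\mu,\delta,\epsilon$, such that the following hold for every finite irreducible reversible chain.
\begin{enumerate}
\item[(i)] If $n\geq CM^2$, then $\PP\big[\max_x|\ell_{T_n}(x)-n|\leq\delta n\big]\geq1-\epsilon$.
\item[(ii)] If $n\leq cM^2$, then $\PP\big[\min_x\ell_{T_n}(x)\geq\delta n\big]\leq\epsilon$.
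\end{enumerate}
\end{theorem}

Thus the blanket time is of order $M^2$, and the cover time is at most of this order. Unlike for ordinary walks, the two can be far apart. Take two states which are switched with probability $p\leq1/2$. Then $M=\EE|g_1|/(2p)$, while $T_n$ covers with probability $1-(1-p)^{n-1}$. So the cover time is of order $M$.

Our second theorem shows that this cannot happen on vertex-transitive graphs of bounded degree. For such a graph, let $\beta(r)$ be the number of vertices in a closed ball of radius $r$, and put
\[
\cE=\max_{1\leq k<|V|}\ \log(k+1)\sum_{i\geq k}\frac1{\lambda_i^2},\qquad
\cG=|V|\max_{1\leq 2^j\leq\diam}\ \log\Big(\frac{2|V|}{\beta(2^j)}\Big)\sum_{i=0}^j\frac{16^i}{\beta(2^i)}.
\]

\begin{theorem}\label{thm-cover}
Let $P$ be the simple random walk on a finite connected vertex-transitive simple graph of degree $D$. With constants depending only on $\mu$ and $D$,
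\[
M^2\asymp\cE\asymp\cG\qquad\text{and}\qquad\PP[T\text{ covers }V]\asymp\frac1M .
\]
Moreover, for every $\epsilon\in(0,1)$ there are $c,C>0$, depending only on $\mu,D,\epsilon$, such that
\[
\PP[T_n\text{ covers }V]\geq1-\epsilon\ \text{ if }n\geq CM^2,\qquad
\PP[T_n\text{ covers }V]\leq\epsilon\ \text{ if }n\leq cM^2 .
\]
\end{theorem}

The formula for $\cG$ is easy to evaluate. For $(\Z/N\Z)^d$ it gives $N^4$ when $d\leq3$, $N^4(\log N)^2$ when $d=4$, and $N^d\log N$ when $d\geq5$. For $(\Z/N\Z)^4\times\Z/L\Z$ with $3\leq L\leq N$ it gives $N^4(L\log N+(\log N)^2)$, so the slab behaves four-dimensionally until $L$ is of order $\log N$. For the ordinary walk on transitive graphs, see \cite{BHT}.

Let us describe the method. When a forest is explored vertex by vertex, the centred local time at $x$ is a martingale whose increments involve the Green function of $x$. Generic chaining then gives Theorem~\ref{thm-blanket}(i). For part (ii), we reveal in advance which of the first vertices to be explored at each site will be childless. This extracts a Bernoulli process from the local times. If all sites receive many visits, the remaining martingale cannot offset the minimum of that process. Since local times are nonnegative, the minimum must be small. An entropy estimate then allows us to replace the Bernoulli process by $\Phi$.

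The entropy estimate and the lower bound in Theorem~\ref{thm-cover} both come from Proposition~\ref{prop-visit}, which holds for every reversible chain and may be useful elsewhere. It bounds the probability of visiting all points of a set in terms of a family of test functions, one vanishing at each point. On transitive graphs, good test functions are supplied by an $L^4$ bound on the gradient of the squared resolvent.

Two questions are not answered here. We do not determine the cover time of a general chain. We also obtain no leading constants, so for tori of dimension $d\geq5$ the theorem of \cite{Z} is sharper than ours.

Section 2 collects estimates on the field and introduces the martingale. Section 3 compares $T_n$ with $T$. Section 4 proves Theorem~\ref{thm-blanket}(i). Section 5 contains the bound on visiting probabilities, and Section 6 uses it to prove Theorem~\ref{thm-blanket}(ii). Transitive graphs are treated in Section 7.

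Constants $c,C$ are positive, may vary between occurrences, and depend only on $\mu$ unless we say otherwise. We write $a\preceq b$ for $a\leq Cb$, and $a\asymp b$ if also $b\preceq a$. The symbols $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ and $\|\cdot\|_1$ refer to the measure $\pi$, and $\pi(f)=\langle f,1\rangle$. The generation of a vertex $v$ is $|v|$.

\section{The bi-Laplacian field and the exploration martingale}

\subsection{Estimates on the field}

Put $\chi_x=1_{\{x\}}/\pi(x)$ and $h_x=\sum_{i\geq1}\psi_i(x)\psi_i/\lambda_i$. Then $\pi(h_x)=0$ and $\Delta h_x=\chi_x-1$. The field $\Phi$ has covariance $\langle h_x,h_y\rangle$. Define
\[
\sigma=\max_x\|h_x\|,\qquad d(x,y)=\|h_x-h_y\|,\qquad\kappa(x,y)=\langle h_x-h_y,\Delta(h_x-h_y)\rangle .
\]
The metric $\kappa$ is the effective resistance for the conductances $\pi(z)P(z,w)$. In particular $\kappa(x,y)\geq1/\pi(x)$ for $x\neq y$.

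For a metric $\rho$ and $\alpha\in\{1,2\}$, recall that
\[
\gamma_\alpha(\rho)=\inf\max_x\sum_{j\geq0}2^{j/\alpha}\diam_\rho\cP_j(x).
\]
The infimum is over increasingly fine partitions $\cP_j$ of $V$ with $|\cP_0|=1$ and $|\cP_j|\leq2^{2^j}$, and $\cP_j(x)$ is the class of $x$. The majorizing measure theorem \cite{T} says that $\gamma_2(d)\asymp M$. We also use the following chaining bound \cite[Theorem 3.5]{D}. If $(X_x)_{x\in V}$ takes values in a normed space and
\[
\PP\big[|X_x-X_y|>\sqrt s\,\rho_2(x,y)+s\rho_1(x,y)\big]\leq2e^{-s}\qquad\text{for all }x,y\text{ and }s\geq0,
\]
then for every $x_0$,
\begin{equation}\label{chain}
\EE\max_x|X_x-X_{x_0}|\preceq\gamma_2(\rho_2)+\gamma_1(\rho_1).
\end{equation}

\begin{lemma}\label{lem-field}
For all $x,y\in V$,
\[
\|h_x-h_y\|_\infty\leq\kappa(x,y)\leq2d(x,y)^2,\qquad\|h_x\|_\infty\leq2\sigma^2,\qquad h_x\geq-2\sigma,\qquad\frac1{\pi(x)}\leq8\sigma^2 .
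\]
Moreover $1/2\leq\sigma\preceq M$ and $\gamma_1(\kappa)\preceq M^2$.
\end{lemma}
\begin{proof}
The function $h=h_x-h_y$ is harmonic off $\{x,y\}$ and has mean zero, and $\kappa(x,y)=h(x)-h(y)$. The maximum principle gives $\|h\|_\infty\leq\kappa(x,y)$. Since $\lambda_i\leq2$, we have $\kappa\leq2d^2$, and hence $\gamma_1(\kappa)\leq2\gamma_2(d)^2$. For the same reason $|h_x(z)|\leq2\sum_i|\psi_i(x)\psi_i(z)|\lambda_i^{-2}\leq2\sigma^2$.

Next, $h_x(z)=\int_0^\infty\sum_{i\geq1}e^{-\lambda_is}\psi_i(x)\psi_i(z)\,ds$. The integrand is at least $-1$, because the heat kernel is nonnegative. The integral over $s>\sigma$ is at most $\sigma^2\sup_{\lambda>0}\lambda e^{-\lambda\sigma}\leq\sigma$ in absolute value. So $h_x\geq-2\sigma$.

We have $1/\pi(x)-1=\|\Delta h_x\|^2\leq4\sigma^2$. Some $x$ has $\pi(x)\leq1/2$, so $\sigma\geq1/2$, and the bound on $1/\pi$ follows. Finally $\pi(\Phi)=0$ gives $\max\Phi\geq\max\{\Phi(x),0\}$, whence $\sigma\preceq M$.
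\end{proof}

\subsection{Exploring a forest}

We use the classical estimates (see \cite{LG,P})
\begin{equation}\label{gw}
\PP[|T|=n]\asymp n^{-3/2},\qquad\PP[|T|\geq n]\asymp n^{-1/2},\qquad\PP[\mathrm{height}(T)>H]\preceq1/H .
\end{equation}
Take an infinite sequence of independent copies of $(T,S)$. List their vertices $v_1,v_2,\dots$ tree after tree, in depth-first order, and put $X_i=S(v_i)$. At step $i$ we reveal $X_i$ if $v_i$ is a root. We then reveal the \emph{family} of $v_i$, meaning the list of positions of its children. Let $\partial_k$ be the set of vertices, other than $v_1,\dots,v_k$, whose positions are known after step $k$. It is empty whenever a tree has just been completed. Write $\ell^{(k)}=\sum_{i\leq k}\chi_{X_i}$.

\begin{lemma}\label{lem-forest}
Let $\cA$ be a set of spatial trees whose sizes lie in $[a,b]$, where $a>0$. Then
\[
\PP[\text{a tree in $\cA$ is completed within $a+b$ steps}]\succeq\sqrt a\ \PP[(T,S)\in\cA].
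\]
\end{lemma}
\begin{proof}
For $j\geq0$, consider the event that the first $j$ trees have total size less than $a$ and the next tree is in $\cA$. These events are disjoint. Since $\EE\min\{|T|,a\}\preceq\sqrt a$, Markov's inequality shows that the first requirement has probability at least $1/2$ for $j\leq c\sqrt a$.
\end{proof}

For $h:V\to\mathbb R$ with $\pi(h)=0$, define
\begin{align*}
N_k(h)&=\sum_{i\leq k}\Big(1_{\{v_i\text{ is a root}\}}h(X_i)+\sum_{w\text{ child of }v_i}h(S(w))-Ph(X_i)\Big),\\
Q_k(h)&=k\|h\|^2+\langle\ell^{(k)},P(h^2)\rangle .
\end{align*}
Each revealed vertex contributes its value of $h$ exactly once to $N_k(h)$. Taking $h=h_x$ gives the basic identity
\begin{equation}\label{identity}
\ell^{(k)}(x)-k=N_k(h_x)-\sum_{w\in\partial_k}h_x(S(w)).
\end{equation}

\begin{lemma}\label{lem-mart}
If $|\theta|\,\|h\|_\infty\leq c$, then $\exp(\theta N_k(h)-C\theta^2Q_k(h))$ is a supermartingale.
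\end{lemma}
\begin{proof}
Let $G$ be the generating function of any offspring law with mean $m$ and a finite exponential moment. Then $\log G(s)=m(s-1)+O((s-1)^2)$ near $s=1$. Substitute $s=P(e^{\theta h})(z)=1+\theta Ph(z)+O(\theta^2P(h^2)(z))$. For the children $w$ of a vertex at $z$, we obtain
\begin{equation}\label{onestep}
\EE\exp\Big(\theta\sum_wh(S(w))-\theta mPh(z)\Big)\leq\exp\big(C\theta^2P(h^2)(z)\big),
\end{equation}
with constants depending on the law. Apply this to $\mu$. When $v_i$ is a root, average afterwards over $X_i$, using $\pi(e^{\theta h})\leq\exp(C\theta^2\|h\|^2)$.
\end{proof}

\section{Comparing conditioned and unconditioned trees}

The conditioning on the exact size destroys the martingales. We remove it with two lemmas, which concern trees only. In both, $F$ is a function from finite plane trees to $[0,1]$.

\subsection{Splitting a conditioned tree}

For $v\in t$, let $t_v$ be the subtree formed by $v$ and its descendants. Let $t^v$ be $t$ with the strict descendants of $v$ deleted.

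\begin{lemma}\label{lem-split}
For every $\epsilon>0$ there are $\eta\in(0,1)$ and $K$ such that, for all $n\geq K$ and all $F$,
\[
\EE\Big[1\wedge\min_{v\in T_n}\big(F((T_n)^v)+F((T_n)_v)\big)\Big]\leq\epsilon+K\sqrt n\ \EE\big[F(T);\ \eta n\leq|T|\leq n\big].
\]
\end{lemma}
\begin{proof}
Call $v$ good if $\eta n\leq|(T_n)_v|\leq(1-\eta)n$. The rescaled height function of $T_n$ converges in law, for the uniform norm, to a multiple of the Brownian excursion \cite{A,MM}. Consider the ancestors of the $\lfloor n/2\rfloor$-th vertex whose heights lie between one third and two thirds of its height. The excursion is continuous, positive on $(0,1)$ and zero at both ends. Hence, for small $\eta$ and large $n$, with probability at least $1-\epsilon$ these ancestors are all good and number at least $\eta\sqrt n$.

A pair $(t,v)$ is determined by $t^v$, a leaf of $t^v$, and $t_v$. Also $\PP[T=t]=\PP[T=t^v]\,\PP[T=t_v]/\mu(0)$. For a good vertex both pieces have size at least $\eta n$. So \eqref{gw} gives
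\[
\EE\sum_{v\text{ good}}\big(F((T_n)^v)+F((T_n)_v)\big)\preceq\eta^{-3/2}\,n\,\EE\big[F(T);\ \eta n\leq|T|\leq n\big].
\]
When there are at least $\eta\sqrt n$ good vertices, we bound the minimum by the average over them.
\end{proof}

\subsection{Increasing functions}

Call $F$ increasing if $F(t^v)\leq F(t)$ for all $t$ and $v\in t$. The next proof uses the pruning of \cite{ADH}, a variant of that of \cite{AP}.

\begin{lemma}\label{lem-prune}
For every $\epsilon>0$ there is $\eta>0$ such that, for all $n$ and all increasing $F$,
\[
\EE F(T)\leq\eta n^{-1/2}\quad\Longrightarrow\quad\EE F(T_n)\leq\epsilon .
\]
\end{lemma}
\begin{proof}
Bounded $n$ are trivial, so let $n$ be large and $p=n^{-1/2}$. Give each vertex of $T$ a mark of type $1$ with probability $p$ and a mark of type $2$ with probability $p$, all independently. For $i=1,2$, obtain $T^{(i)}$ by deleting the strict descendants of all vertices with a mark of type $i$. This is a Galton--Watson tree with offspring law $\mu_p=(1-p)\mu+p\delta_0$. If $t$ has $n$ vertices and $l$ leaves, then
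\[
\frac{\PP[T^{(1)}=t]}{\PP[T=t]}=(1-p)^{n-l}\Big(1-p+\frac p{\mu(0)}\Big)^l=\exp\Big(\frac{l-\mu(0)n}{\mu(0)\sqrt n}+O(1)\Big).
\]
For $t=T_n$ the exponent is tight. Indeed, by the cyclic lemma, $l$ is distributed as the number of zeros among $n$ independent $\mu$-variables conditioned to sum to $n-1$. By the local limit theorem, each half of this sequence has a bounded density with respect to an unconditioned one.

Put $q(T)=\PP[|T^{(1)}|=n\mid T]$. Monotonicity and the Cauchy--Schwarz inequality now give
\[
c(\epsilon)n^{-3/2}\Big(\EE F(T_n)-\frac\epsilon2\Big)\leq\EE\big[F(T^{(1)});|T^{(1)}|=n\big]\leq\big(\EE F(T)\big)^{1/2}\big(\EE q(T)^2\big)^{1/2}.
\]
It therefore suffices to prove
\begin{equation}\label{qsq}
\EE q(T)^2=\PP\big[|T^{(1)}|=|T^{(2)}|=n\big]\preceq n^{-5/2}.
\end{equation}

Let $r_j(m)$ be the probability that $j\geq1$ independent $\mu_p$-trees have total size $m$. By \cite[Chapter 6]{P}, $r_j(m)=\frac jm\PP[Y_1+\dots+Y_m=m-j]$, where the $Y_i$ are independent with law $\mu_p$. We claim that for $m\leq n$,
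\begin{equation}\label{rj}
r_j(m)\preceq jm^{-3/2}\qquad\text{and}\qquad r_j(m)\preceq j^{-2}.
\end{equation}
The first bound holds because the atoms of the sum are $O(m^{-1/2})$, uniformly in $p\leq3/4$. It implies the second when $j\leq4\sqrt m$. If $j>4\sqrt m$, the sum must fall below its mean by $j-pm\geq3j/4$. One half of the sum must then deviate by $3j/8$, which has probability $O(m^2/j^4)$ by the fourth moment. The atoms of the other half are $O(m^{-1/2})$. So $r_j(m)\preceq\sqrt m/j^3\preceq j^{-2}$.

The tree $U=T^{(1)}\cap T^{(2)}$ is a Galton--Watson tree with offspring law $\mu_{2p-p^2}$, so $\PP[|U|=k]\preceq k^{-3/2}$. Let $J_1$ be the total number of children, in $T$, of those leaves of $U$ which carry a mark of type $2$ only. Define $J_2$ symmetrically. Given $U,J_1,J_2$, the trees $T^{(1)}$ and $T^{(2)}$ arise by adding independent $\mu_p$-forests with $J_1$ and $J_2$ roots.

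Given $U$, the leaves contribute independently to $(J_1,J_2)$, and no leaf contributes to both coordinates. The contribution of a leaf to $J_i$ has mean of order $p$, and it is positive with probability of order $p$. Hence $\EE[J_1J_2\mid U]\preceq p^2|U|^2$. By the first bound in \eqref{rj}, the event $|U|\leq n/2$ contributes to \eqref{qsq} at most
\[
C\sum_{k\leq n/2}k^{-3/2}\,p^2k^2\,n^{-3}\preceq n^{-5/2}.
\]
Suppose now that $|U|>n/2$. Binomial tail bounds show that, outside an event of probability $O(e^{-c\sqrt n})$, the tree $U$ has at least $cn$ leaves and $J_1,J_2\geq c\sqrt n$. By the second bound in \eqref{rj}, this case contributes $O(n^{-1/2}\cdot n^{-2})$. This proves \eqref{qsq}.
\end{proof}

\section{The upper bound on the blanket time}

\begin{proof}[Proof of Theorem~\ref{thm-blanket}(i)]
Assume that $n/M^2$ is large. By Lemma~\ref{lem-field}, $n$ is then large and $\max_x1/\pi(x)\leq\delta n/3$.

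Explore the forest of Section 2.2. Let $\tau$ be the first $k$ with $\max\ell^{(k)}>6n$, or $2n$ if that is smaller. For $k\leq\tau$ we have $\max\ell^{(k)}\leq7n$, so $Q_k(h)\leq9n\|h\|^2$. Apply Lemma~\ref{lem-mart} and the maximal inequality, with $|\theta|$ the smaller of $\sqrt{s/n}/\|h\|$ and $c/\|h\|_\infty$. This gives
\[
\PP\Big[\max_{k\leq\tau}|N_k(h)|>C\big(\sqrt{ns}\,\|h\|+s\|h\|_\infty\big)\Big]\leq2e^{-s}.
\]
We use this for $h=h_x-h_y$ and for $h=h_{x_0}$, regarding $(N_{k\wedge\tau}(h_x))_{k\leq2n}$ as a vector with the supremum norm. By \eqref{chain} and Lemma~\ref{lem-field}, the variable $N^*=\max_x\max_{k\leq\tau}|N_k(h_x)|$ satisfies
\[
\EE N^*\preceq\sqrt n\,M+M^2\preceq\sqrt n\,M .
\]

Let $Z_k$ be the total number of children of $v_1,\dots,v_k$, minus $k$. This is a centred random walk with finite variance, and $|\partial_k|\leq1+2\max_{j\leq k}|Z_j|$. So $\partial^*=\max_{k\leq2n}|\partial_k|$ has mean $O(\sqrt n)$. Consequently
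\begin{equation}\label{good}
N^*+2\sigma\partial^*\leq\delta n/6
\end{equation}
holds with probability at least $1-CM/(\delta\sqrt n)$. Since $h_x\geq-2\sigma$, identity \eqref{identity} shows that on this event $\max\ell^{(\tau)}\leq3n$. Therefore $\tau=2n$.

Write $Y(t)=\max_x|\ell_t(x)-|t||$. Apply \eqref{identity} just before the start of a tree and at its end. On the event \eqref{good}, every tree $t$ completed within $2n$ steps has $Y(t)\leq2N^*\leq\delta n/3$. Put $F(t)=\PP[Y(t)>\delta n/3]$. Lemma~\ref{lem-forest} gives, for each $\eta\in(0,1)$,
\begin{equation}\label{window}
\sqrt{\eta n}\ \EE\big[F(T);\ \eta n\leq|T|\leq n\big]\preceq\frac M{\delta\sqrt n}.
\end{equation}

Finally, for a fixed tree $t$ and $v\in t$ we have
\[
Y(t)\leq Y(t^v)+Y(t_v)+\max_x1/\pi(x).
\]
The position $S(v)$ has law $\pi$, so $\PP[Y(t)>\delta n]\leq F(t^v)+F(t_v)$. Lemma~\ref{lem-split}, applied with $\epsilon/2$, and \eqref{window} yield
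\[
\PP[Y(T_n)>\delta n]\leq\frac\epsilon2+C(\epsilon)\frac M{\delta\sqrt n}.\qedhere
\]
\end{proof}

\section{The probability of visiting every point of a set}

\subsection{A bound in terms of test functions}

For $f:V\to[0,1]$ put
\[
\Theta[f]=\frac{(Pf-f)_+}{\sqrt{Pf}},
\]
with the value $0$ where $Pf=0$. We write $\avg$ for the uniform average over the set $A$ below.

\begin{prop}\label{prop-visit}
Let $A\subseteq V$ be nonempty. For $x\in A$ let $f_x:V\to[0,1]$ satisfy $f_x(x)=0$, and write $\Theta_x=\Theta[f_x]$. Suppose that for some $\alpha,a>0$ and $\nu\geq1$,
\[
\avg_xf_x\geq\alpha\ \text{ on }V,\qquad\max_x\|\Theta_x\|^2\leq a,\qquad\big\|\avg_x\Theta_x\big\|^2\leq a/\nu .
\]
Then for every integer $H\geq1$,
\[
\PP[\text{generations $0,\dots,H$ of $T$ visit every point of }A]\preceq\frac{Ha}{\alpha^2\log(\nu+1)}.
\]
\end{prop}

\begin{proof}
For each $x$ we construct a change of measure under which $x$ is never visited. We then compare the average of these measures with $\PP$.

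\emph{The changes of measure.} Put $p_x(w)=1$ if $f_x(w)=0$, and $p_x(w)=(1-f_x(w)/Pf_x(w))_+$ otherwise, the latter being $0$ if $Pf_x(w)=0$. Then
\begin{equation}\label{super}
p_x(x)=1,\qquad(1-p_x)Pf_x\leq f_x,\qquad\Theta_x=p_x\sqrt{Pf_x}.
\end{equation}
For a family $\bw=(w_1,\dots,w_k)$ let $q_x(\bw)=1-\prod_i(1-p_x(w_i))$, so that $q_x(\emptyset)=0$. Write $\EE_z$ for expectation over the family of a vertex at $z$, and define
\[
\Lambda_x(z,\bw)=1-q_x(\bw)+1_{\{\bw=\emptyset\}}\frac{\EE_zq_x}{\mu(0)}.
\]
This is the density of the law obtained by erasing the family with probability $q_x(\bw)$. It has mean one, and it vanishes if a child is at $x$. The covariance of $\Lambda_x$ and $\Lambda_y$ is
\[
c_{xy}(z)=\EE_z[q_xq_y]+\frac{\EE_zq_x\,\EE_zq_y}{\mu(0)}.
\]
Since $0\leq q_x(\bw)\leq\sum_ip_x(w_i)$, we have
\begin{equation}\label{cov}
0\leq c_{xy}\leq\tfrac12(c_{xx}+c_{yy}),\qquad c_{xy}\preceq P(p_xp_y)+Pp_x\,Pp_y .
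\end{equation}

Let $\PP_{xy}$ be the branching measure in which the root is placed according to $f_xf_y\pi$, and the law of the family of a vertex at $z$ is multiplied by $\Lambda_x\Lambda_y/(1+c_{xy}(z))$. Define $\PP_x$ in the same way from $f_x\pi$ and $\Lambda_x$. Under either measure, a vertex at $z$ has on average at most $P(z,w)(1-p_x(w))$ children at $w$. Let $\pi(z)\rho_j(z)$ be the expected number of vertices of generation $j$ at $z$. By reversibility, $\rho_{j+1}\leq(1-p_x)P\rho_j$. So \eqref{super}, induction and symmetry give
\begin{equation}\label{density}
\rho_j\leq f_x\ \text{ under }\PP_x,\qquad\rho_j\leq\min\{f_x,f_y\}\leq\sqrt{f_xf_y}\ \text{ under }\PP_{xy}.
\end{equation}

\emph{The stopped densities.} Explore the vertices of $T$ in generations $0,\dots,H-1$ in breadth-first order. Let $X_i$ and $\bw_i$ be their positions and families. Fix $b>0$, and say that $x$ is \emph{active} at step $i$ if $\sum_{j\leq i}c_{xx}(X_j)\leq b$. This is known before $\bw_i$ is revealed. Thus
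\[
W_x(k)=f_x(S(o))\prod_{i\leq k:\ x\text{ active at }i}\Lambda_x(X_i,\bw_i)
\]
is a martingale. Write $W_x$ for its final value, $Z=\avg_xW_x$, and $Z_0=\avg_xW_x(0)\geq\alpha$.

If $x$ is visited and stays active throughout, then $W_x=0$. So on the event in the statement, $Z$ equals $Z'=\avg_xW_x1_{\{x\text{ becomes inactive}\}}$. The probability of that event is therefore at most
\begin{equation}\label{two}
\frac2\alpha\,\EE Z'+\frac4{\alpha^2}\,\EE(Z-Z_0)^2 .
\end{equation}

We have $\EE Z'=\avg_x\PP_x[x\text{ becomes inactive}]$. By Markov's inequality, \eqref{cov} and \eqref{density},
\[
\PP_x[x\text{ becomes inactive}]\leq\frac Hb\langle f_x,c_{xx}\rangle\preceq\frac Hb\langle f_x,P(p_x^2)\rangle=\frac Hb\|\Theta_x\|^2\leq\frac{Ha}b .
\]

Orthogonality of martingale increments gives
\[
\EE(Z-Z_0)^2=\avg_{x,y}\sum_i\EE\big[W_x(i-1)W_y(i-1)c_{xy}(X_i);\ \text{step $i$ exists, $x$ and $y$ are active at }i\big].
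\]
On the event inside the expectation, $W_x(i-1)W_y(i-1)$ is the density of $\PP_{xy}$ for the first $i-1$ steps, multiplied by $\prod_{j<i}(1+c_{xy}(X_j))$. This product is at most $e^b$ by \eqref{cov}. Hence, by \eqref{density},
\[
\EE(Z-Z_0)^2\leq e^bH\avg_{x,y}\big\langle\sqrt{f_xf_y},c_{xy}\big\rangle .
\]
Put $\Gamma(z,w)=\avg_x\sqrt{f_x(z)}\,p_x(w)$. By \eqref{cov}, the last average is at most a constant times
\[
\sum_z\pi(z)\Big[\sum_wP(z,w)\Gamma(z,w)^2+\Big(\sum_wP(z,w)\Gamma(z,w)\Big)^2\Big]\leq2\sum_{z,w}\pi(z)P(z,w)\Gamma(z,w)^2 .
\]
By reversibility and the Cauchy--Schwarz inequality,
\[
\sum_{z,w}\pi(z)P(z,w)\Gamma(z,w)^2=\avg_{x,y}\big\langle p_xp_y,P\sqrt{f_xf_y}\,\big\rangle\leq\avg_{x,y}\langle\Theta_x,\Theta_y\rangle\leq\frac a\nu .
\]
So \eqref{two} is at most $CHa\alpha^{-2}(1/b+e^b/\nu)$. Take $b=\frac12\log(\nu+1)$.
\end{proof}

\subsection{Points which are separated in resistance}

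The following consequence plays the role of the lower bound of Matthews \cite{M} for ordinary walks; compare also \cite{KKLV}.

\begin{corollary}\label{cor-matthews}
Let $A$ consist of $m\geq4$ points with mutual $\kappa$-distances at least $\rho$. Then generations $0,\dots,H$ of $T$ visit all of them with probability at most $CH/(\rho\log m)$.
\end{corollary}
\begin{proof}
For $x\in A$, let $\omega_x(z)$ be the probability that the chain started at $z$ first hits $A$ at $x$. Reduce the network to $A$, which preserves effective resistances. The new conductances $c'(x,y)$ satisfy $\sum_{y\neq x}c'(x,y)=\langle\omega_x,\Delta\omega_x\rangle$. Foster's identity (see \cite{LP}) states that $\sum_{\{x,y\}}c'(x,y)\kappa(x,y)=m-1$. Hence the set $A'$ of points with $\langle\omega_x,\Delta\omega_x\rangle\leq4/\rho$ has at least $m/2$ elements.

For $x\in A'$ let $F_x=\min\{1,2-2\omega_x\}$ and $f_x=F_x^2$. The triangle inequality in $L^2(P(z,\cdot))$ gives
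\[
\Theta_x(z)\leq2\big(\sqrt{Pf_x(z)}-F_x(z)\big)_+\leq2\Big(\sum_wP(z,w)(F_x(w)-F_x(z))^2\Big)^{1/2}.
\]
So $\|\Theta_x\|^2\leq8\langle F_x,\Delta F_x\rangle\leq128/\rho$. The sets $\{f_x<1\}=\{\omega_x>1/2\}$ are disjoint, and each contains the support of $\Theta_x$. Proposition~\ref{prop-visit} therefore applies to $A'$ with $\alpha=1/2$, $a=128/\rho$ and $\nu=|A'|$.
\end{proof}

\section{The lower bound on the blanket time}

The main result of this section concerns the unconditioned tree.

\begin{theorem}\label{thm-lower}
For every $\eta>0$ there is $K=K(\mu,\eta)$ such that, for every chain and every $u>0$,
\[
\PP\big[\min_x\ell_T(x)\geq u\big]\geq\eta u^{-1/2}\quad\Longrightarrow\quad M^2\leq Ku .
\]
\end{theorem}

Theorem~\ref{thm-blanket}(ii) follows by taking $u=\delta n$ and applying Lemma~\ref{lem-prune} to the increasing function $F(t)=\PP[\min\ell_t\geq\delta n]$.

For the rest of the section we assume the hypothesis of Theorem~\ref{thm-lower}, and constants may depend on $\eta$. Note that $u\geq\eta^2$. Let $\cA$ be the set of spatial trees with $\min\ell_t\geq u$, at most $n_1$ vertices and height at most $H$. All these trees have at least $u$ vertices. By \eqref{gw}, we can choose integers $n_1\asymp u$ and $H\asymp\sqrt u$ so that
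\begin{equation}\label{hyp}
\PP[\cA]:=\PP[(T,S)\in\cA]\succeq u^{-1/2}.
\end{equation}

\subsection{Variance and entropy estimates}

\begin{lemma}\label{lem-var}
We have $\max_x1/\pi(x)\preceq u$, $\ 1/\lambda_1\preceq\sqrt u$ and $\sigma^2\preceq u$.
\end{lemma}
\begin{proof}
The expected number of visits to $x$ in generations $0,\dots,H$ is $(H+1)\pi(x)$. This is at least $\PP[\cA]$, which gives the first bound.

Next consider $\sum_{|v|\leq H}(\psi_1(S(v))-\psi_1(S(o)))^2$. Its mean is $\sum_{k\leq H}2(1-(1-\lambda_1)^k)\preceq\lambda_1H^2$. On $\cA$ it is at least $u\|\psi_1-\psi_1(S(o))\|^2\geq u$. So $\PP[\cA]\preceq\lambda_1$, which gives the second bound.

For the third, fix $x$ and let $R=(H^{-1}+\Delta)^{-1}\chi_x$ and $a=H/(H+1)$. Then $R\geq0$, $\pi(R)=H$ and $R=a\chi_x+aPR$. During the exploration of the single tree $T$, the process
\[
Z_k=\sum_{i\leq k}a^{|v_i|+1}\chi_x(X_i)+\sum_{w\in\partial_k}a^{|w|}R(S(w)),\qquad Z_0=R(S(o)),
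\]
is a nonnegative martingale. With probability $\mu(0)$ the vertex $v_i$ is childless, and the increment is then $-r_i$, where $r_i=a^{|v_i|+1}PR(X_i)$.

The function $e^s-1-s$ is nonnegative, and it is at least $s^2/2$ for $s\geq0$. So for $\theta>0$ the process $e^{-\theta Z_k}/\Pi_k$ is a bounded submartingale, where $\Pi_k=\prod_{i\leq k}(1+\mu(0)\theta^2r_i^2/2)$. It follows that
\[
\EE\big[1-\Pi_{|T|}^{-1}\big]\leq\EE\big[1-e^{-\theta Z_0}\big]\leq\theta H .
\]
On $\cA$ we have $a^{|v_i|+1}\geq1/4$, so $\sum_ir_i^2\geq u\|PR\|^2/16$. The choice $\theta=1/(\sqrt u\,\|PR\|)$ gives $\PP[\cA]\preceq\theta H\preceq1/\|PR\|$. Thus $\|R\|\leq\pi(x)^{-1/2}+\|PR\|\preceq\sqrt u$. Expanding in eigenfunctions,
\[
\|h_x\|\leq\Big(1+\frac1{H\lambda_1}\Big)\|R\|\preceq\sqrt u.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-entropy}
We have $\gamma_1(\kappa)\preceq\sqrt u\,M$. If $(g_x)_{x\in V}$ are standard Gaussian variables, then $\EE\max_x|g_x|/\sqrt{\pi(x)}\preceq\sqrt u$.
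\end{lemma}
\begin{proof}
If $m\geq2$ points have mutual $\kappa$-distances at least $\rho$, then
\begin{equation}\label{pack}
\rho\log m\preceq u .
\end{equation}
For $m\geq4$ this follows from Corollary~\ref{cor-matthews} and \eqref{hyp}. For $m<4$ it follows from $\kappa\leq8\sigma^2\preceq u$.

So for every $j\geq0$ there is a partition $\mathcal B_j$ of $V$ into at most $2^{2^j}$ sets of $\kappa$-diameter $O(2^{-j}u)$. Let $(\cP_j)$ attain $\gamma_2(d)$. Put $\cP'_0=\cP'_1=\{V\}$, and let $\cP'_{j+2}$ be the common refinement of $\cP_j,\mathcal B_0,\dots,\mathcal B_j$. It has at most $2^{2^{j+2}}$ classes. We now have two bounds on the $\kappa$-diameter of a class, the second coming from $\kappa\leq2d^2$. Their geometric mean gives
\[
\diam_\kappa\cP'_{j+2}(x)\preceq2^{-j/2}\sqrt u\,\diam_d\cP_j(x).
\]
In the same way $\diam_\kappa V\preceq\sqrt u\,\diam_dV$. Summing with weights $2^j$ proves the first claim.

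List the points so that $\pi(x_1)\leq\pi(x_2)\leq\cdots$. The first $k$ have mutual $\kappa$-distances at least $1/\pi(x_k)$. By \eqref{pack}, and Lemma~\ref{lem-var} for $k=1$, we get $1/\pi(x_k)\preceq u/\log(k+1)$. The second claim follows because $\EE\sup_k|g_{x_k}|/\sqrt{\log(k+1)}\preceq1$.
\end{proof}

\subsection{A Bernoulli process inside the local times}

Put $u_z=\lceil u\pi(z)\rceil$. By Lemma~\ref{lem-var}, $u_z\asymp u\pi(z)$. Let $I=\{(z,j):z\in V,\ 1\leq j\leq u_z\}$, and define vectors $t_x\in\mathbb R^I$ by $t_x(z,j)=Ph_x(z)$. Writing $|\cdot|_2$ and $|\cdot|_\infty$ for the usual norms on $\mathbb R^I$, we have
\begin{equation}\label{norms}
|t_x|_2\preceq\sqrt u\,\sigma\preceq u,\qquad|t_x-t_y|_2\preceq\sqrt u\,d(x,y),\qquad|t_x-t_y|_\infty\leq\kappa(x,y).
\end{equation}
Let $(\varepsilon_i)_{i\in I}$ be independent uniform signs, and put $b=\EE\max_x\sum_i\varepsilon_it_x(i)$.

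\begin{lemma}\label{lem-bern}
We have $b\preceq u$.
\end{lemma}
\begin{proof}
We generate the forest of Section 2.2 from stacks, in the manner of Diaconis and Fulton \cite{DF}. Each site $z$ holds an infinite sequence of independent families for a vertex at $z$. The $j$-th vertex explored at $z$ uses the $j$-th of them. The roots are placed independently of the stacks.

For $i=(z,j)\in I$, let $\xi_i$ be the indicator that the $j$-th family at $z$ is nonempty. Let $\zeta_i=\xi_i/(1-\mu(0))-1$, and let $\cF$ be the $\sigma$-field generated by these variables. Define
\[
W(x)=\sum_{i\in I}\zeta_it_x(i),\qquad W^+=\max_xW(x),\qquad W^-=-\min_xW(x).
\]
Both $W^+$ and $W^-$ are nonnegative, since $\pi(W)=0$. The $\zeta_i$ are independent, centred and two-valued. So $\pm\zeta_i$ lie between $c\varepsilon_i$ and $C\varepsilon_i$ in the convex order, and
\begin{equation}\label{Wmom}
\EE W^+\asymp\EE W^-\asymp b,\qquad\mathrm{Var}(W^-)\preceq\max_x|t_x|_2^2\preceq u^2 .
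\end{equation}
The variance bound is the one-sided form of the Efron--Stein inequality \cite[Theorem 3.1]{BLM}.

Let $N'_k(h_x)$ be $N_k(h_x)$ minus the sum of $\zeta_it_x(i)$ over those $i\in I$ used in the first $k$ steps. We claim that Lemma~\ref{lem-mart} holds for $N'$, conditionally on $\cF$, with new constants. Indeed, a family with $\xi_i=0$ contributes nothing to $N'$. A family with $\xi_i=1$ contributes the quantity in \eqref{onestep}, for the law $\mu$ conditioned to be positive. The other families and the roots are unaffected by the conditioning.

Take $\theta=\vartheta/\sigma^2$, where $0<\vartheta\leq c$. By the maximal inequality, there are variables $U_x\geq0$ with $\EE[U_x\mid\cF]\leq1$ such that, for all $k$,
\begin{equation}\label{rem}
N'_k(h_x)\leq\frac{\sigma^2}\vartheta U_x+\frac{C\vartheta}{\sigma^2}Q_k(h_x).
\end{equation}

Let $B$ be the event that a tree in $\cA$ is completed within $u+n_1$ steps. By Lemma~\ref{lem-forest} and \eqref{hyp}, $\PP[B]\geq c$. On $B$, let $\tau$ be the first such completion time. At that time all families indexed by $I$ have been used, and $\partial_\tau$ is empty. So \eqref{identity} reads
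\[
\ell^{(\tau)}(x)=\tau+W(x)+N'_\tau(h_x).
\]
Let $m=\max_z\EE[\ell^{(\tau)}(z)1_B\mid\cF]$, which is finite. Since $\pi(P(h_x^2))\leq\sigma^2$, we have $\EE[Q_\tau(h_x)1_B\mid\cF]\leq\sigma^2(u+n_1+m)$. Combining this with \eqref{rem} and $\sigma^2\preceq u$, we obtain for every $x$
\begin{equation}\label{key}
0\leq\EE\big[\ell^{(\tau)}(x)1_B\mid\cF\big]\leq W(x)\,\PP[B\mid\cF]+C\Big(\frac u\vartheta+\vartheta m\Big).
\end{equation}

We use \eqref{key} twice. First fix $\vartheta$ with $C\vartheta\leq1/2$ and maximize over $x$. This gives $m\preceq u+W^+$. Next, for arbitrary $\vartheta\leq c$, choose $x$ to minimize $W$, and take expectations. This gives
\[
\EE[W^-1_B]\preceq u/\vartheta+\vartheta b .
\]
On the other hand, \eqref{Wmom} gives $\EE[W^-1_B]\geq\PP[B]\,\EE W^--Cu\geq cb-Cu$. Taking $\vartheta$ to be a small constant completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-lower}}

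It remains to replace the signs by Gaussian variables. This step is a version of Talagrand's comparison of Bernoulli and Gaussian processes under a control in the supremum norm \cite{T}. We include the short argument.

Let $(g_i)_{i\in I}$ and $(g_z)_{z\in V}$ be independent standard Gaussian variables, and put $b'=\EE\max_x\sum_ig_it_x(i)$. Since $u_z\geq u\pi(z)$, the contraction principle gives
\[
b'\geq\sqrt u\ \EE\max_x\sum_z\sqrt{\pi(z)}\,g_zPh_x(z).
\]
The field $\Phi$ has the law of $\big(\sum_z\sqrt{\pi(z)}g_zh_x(z)\big)_x$, and $h_x=Ph_x+\chi_x-1$. The second claim of Lemma~\ref{lem-entropy} therefore yields
\begin{equation}\label{g1}
\sqrt u\,M\leq b'+Cu .
\end{equation}

Fix $L\geq1$, and split $g_i$ into $g_i1_{\{|g_i|\leq L\}}$ and $Y_i=g_i1_{\{|g_i|>L\}}$. By contraction, the first part contributes at most $Lb$ to $b'$. The variables $Y_i$ are symmetric, and
\[
\EE e^{\theta Y_i}\leq e^{e_L\theta^2}\quad\text{for }|\theta|\leq L/4,\qquad\text{where }e_L=\EE\big[g_i^2e^{g_i^2/4};|g_i|>L\big].
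\]
By \eqref{norms} and Chernoff's bound, the process $\sum_iY_it_x(i)$ satisfies the hypothesis of \eqref{chain} with $\rho_2=C\sqrt{e_Lu}\,d$ and $\rho_1=C\kappa/L$. Lemmas~\ref{lem-entropy} and~\ref{lem-bern} now give
\[
b'\leq CLu+C\big(\sqrt{e_L}+1/L\big)\sqrt u\,M ,
\]
with $C$ independent of $L$. Since $e_L\to0$, we can choose $L$ so that the last term is at most $\sqrt u\,M/2$. Together with \eqref{g1}, this gives $M\preceq\sqrt u$.\qed

\section{Cover times of vertex-transitive graphs}

In this section $P$ is as in Theorem~\ref{thm-cover}, and constants may depend on $D$. We prove two propositions.

\begin{prop}\label{prop-cover}
$\PP[T\text{ covers }V]\preceq\cE^{-1/2}$.
\end{prop}
\begin{prop}\label{prop-growth}
$M^2\preceq\cG\preceq\cE$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-cover}]
Theorem~\ref{thm-blanket}(i) gives the statement for $n\geq CM^2$. With \eqref{gw}, it also gives $\PP[T\text{ covers }V]\succeq1/M$. Proposition~\ref{prop-cover} then implies $\cE\preceq M^2$. By Proposition~\ref{prop-growth}, we get $M^2\asymp\cE\asymp\cG$ and $\PP[T\text{ covers }V]\asymp1/M$. The statement for $n\leq cM^2$ follows from Lemma~\ref{lem-prune}, applied to $F(t)=\PP[t\text{ covers }V]$.
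\end{proof}

Both propositions use the following facts. Let $\lambda$ be an eigenvalue of multiplicity $m$. Then for all vertices $z$ and all neighbours $w$ of $z$,
\begin{equation}\label{eig}
\sum_{i:\lambda_i=\lambda}\psi_i(z)^2=m,\qquad\sum_{i:\lambda_i=\lambda}(\psi_i(w)-\psi_i(z))^2\leq2D\lambda m .
\end{equation}
Indeed, by transitivity, neither the first sum nor the average of the second over $w$ depends on $z$. Their $\pi$-means are $m$ and $2\lambda m$.

\subsection{Test functions from the squared resolvent}

The use of a fourth power, together with an $L^4$ gradient bound, is familiar from the study of removable singularities of $\Delta v=v^2$ \cite{BP}. Here the gradient bound comes from an interpolation of Hausdorff--Young type.

\begin{proof}[Proof of Proposition~\ref{prop-cover}]
Let $k$ attain the maximum in $\cE$, and let $\lambda=\lambda_k$. Put
\[
\Sigma=\sum_{i\geq0}\frac1{(\lambda+\lambda_i)^2},\qquad\nu=\lambda^2\Sigma,\qquad\varphi_x=\frac1\Sigma(\lambda+\Delta)^{-2}\chi_x .
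\]
Then $\nu\geq1+k/4$ and $\Sigma\geq\frac14\sum_{i\geq k}\lambda_i^{-2}$, so that $\Sigma\log(\nu+1)\succeq\cE$.

The kernel $\varphi_x(z)$ is symmetric, nonnegative and positive definite. By \eqref{eig} it equals $1$ on the diagonal, so $0\leq\varphi_x\leq1$. Also $\avg_{x\in V}\varphi_x=1/\nu\leq4/5$. We apply Proposition~\ref{prop-visit} with
\[
A=V,\qquad f_x=(1-\varphi_x)^4 .
\]
By Jensen's inequality we may take $\alpha=5^{-4}$.

Fix $x$ and omit it from the notation. Let $\Gamma(z)=\big(\sum_wP(z,w)(\varphi(w)-\varphi(z))^4\big)^{1/2}$. For $s,s'\geq0$ we have $s'^4-s^4\leq4s^3(s'-s)+6(s^2+s'^2)(s'-s)^2$. Averaging over a step and using the Cauchy--Schwarz inequality gives
\[
Pf-f\leq4\sqrt f\,|\Delta\varphi|+6\big(\sqrt f+\sqrt{Pf}\big)\Gamma .
\]
Hence
\begin{equation}\label{theta}
\Theta[f]\leq4|\Delta\varphi|+12\,\Gamma .
\end{equation}

We first bound the $L^1$ norms. We have $\Sigma\Delta\varphi=(\lambda+\Delta)^{-1}\chi_x-\lambda\Sigma\varphi$, a difference of two nonnegative functions of mean $1/\lambda$. So $\|\Delta\varphi\|_1\leq2/(\lambda\Sigma)$. Also $\Gamma(z)\leq\sqrt D\sum_wP(z,w)(\varphi(w)-\varphi(z))^2$, so
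\[
\|\Gamma\|_1\leq2\sqrt D\,\langle\varphi,\Delta\varphi\rangle\preceq\frac1{\lambda\Sigma}.
\]
By transitivity, the function $\avg_x\Theta_x$ is constant, with value $\|\Theta[f]\|_1$. Therefore
\begin{equation}\label{L1}
\big\|\avg_x\Theta_x\big\|^2\preceq\frac1{\lambda^2\Sigma^2}=\frac1{\nu\Sigma}.
\end{equation}

We turn to the $L^2$ norms. By \eqref{eig}, $\|\Delta\varphi\|^2=\Sigma^{-2}\sum_i\lambda_i^2(\lambda+\lambda_i)^{-4}\leq1/\Sigma$. To bound $\Gamma$, let $m$ be a function on the nonzero spectrum, and define a function on oriented edges by
\[
\mathcal Tm(z,w)=\sum_{i\geq1}\frac{m(\lambda_i)}{\sqrt{\lambda_i}}\,\psi_i(x)\big(\psi_i(w)-\psi_i(z)\big).
\]
Give the edges the measure $\pi(z)P(z,w)$, and give each eigenvalue its multiplicity as weight. Orthogonality, \eqref{eig} and the Cauchy--Schwarz inequality in each eigenspace yield
\[
\|\mathcal Tm\|_{L^2}=\sqrt2\,\|m\|_{\ell^2},\qquad\|\mathcal Tm\|_{L^\infty}\leq\sqrt{2D}\,\|m\|_{\ell^1}.
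\]
By the Riesz--Thorin theorem, $\|\mathcal Tm\|_{L^4}\preceq\|m\|_{\ell^{4/3}}$. Take $m(s)=\sqrt s/(\lambda+s)^2$. Then $\mathcal Tm(z,w)=\Sigma(\varphi(w)-\varphi(z))$ and $m(s)^{4/3}\leq(\lambda+s)^{-2}$. So
\[
\|\Gamma\|^2=\Sigma^{-4}\|\mathcal Tm\|_{L^4}^4\preceq\Sigma^{-4}\Sigma^3=1/\Sigma .
\]

By \eqref{theta} and \eqref{L1}, Proposition~\ref{prop-visit} applies with $a=C/\Sigma$. Using \eqref{gw}, we conclude that
\[
\PP[T\text{ covers }V]\preceq\frac H\cE+\frac1H .
\]
Since $\cE\succeq1$, the choice $H=\lceil\sqrt\cE\,\rceil$ finishes the proof.
\end{proof}

\subsection{The spectrum and the volume growth}

We use the following theorem of Tessera and Tointon, which extends a result of Tao \cite{Tao} for Cayley graphs. We state it for the exponent $6$.

\begin{theorem}[{\cite[Corollary 1.4]{TT}}]\label{thm-TT}
There is an absolute constant $n_0$ with the following property. Suppose that a connected, locally finite vertex-transitive graph satisfies $\beta(n)\leq n^6\beta(1)$ for some $n\geq n_0$. Then $\beta(mn)\asymp f(m)\beta(n)$ for all integers $m\geq1$, where $f:[1,\infty)\to[1,\infty)$ is continuous, nondecreasing and piecewise monomial, with $f(1)=1$. The degrees of the pieces are nonnegative integers. These degrees, the number of pieces and the implied constants are bounded by absolute constants.
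\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop-growth}]
Let $J=\lfloor\log_2\diam\rfloor$, and put
\[
k_j=\frac{|V|}{\beta(2^j)},\qquad s_j=16^jk_j,\qquad L_j=\log(2k_j).
\]
Then $\cG=\max_{0\leq j\leq J}L_j(s_0+\dots+s_j)$. The term $j=0$ shows that $\cG\succeq|V|\log|V|$. The term $k=\lfloor|V|/2\rfloor$ shows that $\cE\succeq|V|\log|V|$.

\emph{Growth estimates.} Let $j_0$ be the least $j$ with $2^j\geq\max\{n_0,16\}$ and $\beta(2^j)\leq64^j$. It may exceed $J$. We have $\beta(r)\succeq r^6$ for $r<2^{j_0}$, and hence
\begin{equation}\label{small}
\sum_{j<j_0}s_j\preceq|V| .
\end{equation}
The same lower bound, together with Theorem~\ref{thm-TT} for $n=2^{j_0}$, gives
\begin{equation}\label{doubling}
\beta(2^j)\preceq(2^j/r)^C\beta(r)\qquad\text{for }j\geq j_0\text{ and }0<r\leq2^j .
\end{equation}
Theorem~\ref{thm-TT} also splits $\{j_0,\dots,J\}$ into boundedly many intervals, on each of which $s_j\asymp A2^{ej}$ for some $A>0$ and some integer $e$. Finally,
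\begin{equation}\label{Lj}
L_j\asymp J-j+1\qquad\text{for }j_0\leq j\leq J .
\end{equation}
The upper bound follows from \eqref{doubling}. The lower bound follows by placing disjoint balls of radius $2^j$ along a longest geodesic.

\emph{Counting eigenvalues.} We use the spectral embedding argument of Lyons and Oveis Gharan \cite{LO}. Suppose that exactly $m\geq1$ nonzero eigenvalues are at most $\lambda$. Let $\Pi(x,y)=\sum\psi_i(x)\psi_i(y)$, summed over these eigenvalues, and put $r=(2D\lambda)^{-1/2}$. By \eqref{eig}, the vectors $(\psi_i(x))_i$ have squared length $m$, and their squared distance is at most $m$ when $\dist(x,y)\leq r$. So $\Pi(x,y)\geq m/2$ for such pairs. The function $\Pi(x,\cdot)$ has mean zero and squared norm $m$. Therefore
\[
r<\diam\qquad\text{and}\qquad m\leq4|V|/\beta(r).
\]
For $j\geq1$, let $I_j$ be the set of $i\geq1$ with $2^j\leq(2D\lambda_i)^{-1/2}<2^{j+1}$. Let $I_0$ contain the remaining $i\geq1$. We have shown that $I_j$ is empty for $j>J$ and that $|I_j|\preceq k_j$. Also $\lambda_i\asymp4^{-j}$ for $i\in I_j$.

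\emph{Proof of $M^2\preceq\cG$.} For $j_1\leq j_2$, let $\Phi_{j_1,j_2}$ be the part of $\Phi$ with indices in $I_{j_1}\cup\dots\cup I_{j_2}$, and put $s=s_{j_1}+\dots+s_{j_2}$. By \eqref{eig}, this field has variance $O(s)$, and its increment across an edge has variance $O(4^{-j_1}s)$. By \eqref{small}, the part of $\Phi$ with $j<j_0$ has expected maximum at most $C\sqrt{|V|\log|V|}\preceq\sqrt\cG$.

Let $j_1\geq j_0$. By \eqref{doubling}, for $r\leq2^{j_1}$ the graph is covered by at most $|V|/\beta(r/2)\preceq k_{j_1}(2^{j_1}/r)^C$ balls of radius $r$. Dudley's entropy bound gives
\begin{equation}\label{band}
\EE\max\Phi_{j_1,j_2}\preceq\sqrt{sL_{j_1}} .
\end{equation}
Now take one of the intervals $\{j_1,\dots,j_2\}$ on which $s_j\asymp A2^{ej}$. If $e\neq0$, apply \eqref{band} to each $j$ separately. By \eqref{Lj}, the sum $\sum_j\sqrt{s_jL_j}$ is at most a constant times its largest term, which is at most $\sqrt\cG$. If $e=0$, let $j=\lfloor(j_1+j_2)/2\rfloor$. Then $s\preceq s_{j_1}+\dots+s_j$ and $L_{j_1}\preceq L_j$, so the right side of \eqref{band} is again $O(\sqrt\cG)$. Adding the boundedly many contributions gives $M\preceq\sqrt\cG$.

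\emph{Proof of $\cG\preceq\cE$.} By \eqref{small}, it suffices to bound $L_j(s_{j_0}+\dots+s_j)$ for $j_0\leq j\leq J$. Choose a maximal set of vertices at mutual distances at least $2^j$, containing two vertices which realize the diameter. It has $m\geq\max\{2,k_j\}$ points.

For $x$ in this set, the functions $(2^{j-2}-\dist(x,\cdot))_+$ have disjoint and nonadjacent supports. By \eqref{doubling}, each has Rayleigh quotient $O(4^{-j})$. So $\lambda_{m-1}\preceq4^{-j}$ by the min-max principle. Since $m-1\geq k_j/2$, we get
\[
\lambda_i\leq C4^{-j}\qquad\text{for }1\leq i\leq\lceil k_j/2\rceil .
\]
Put $k=\lceil k_j/4\rceil$. For $j_0\leq j'\leq j$, the last display at scale $j'$ provides at least $k_{j'}/4$ indices $i\geq k$ with $\lambda_i\leq C4^{-j'}$. Hence
\[
\sum_{j'=j_0}^js_{j'}\leq4\sum_{i\geq k}\ \sum_{j'\geq0:\ \lambda_i\leq C4^{-j'}}16^{j'}\preceq\sum_{i\geq k}\lambda_i^{-2}.
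\]
Since $L_j\preceq\log(k+1)$, the proof is complete.
\end{proof}

\end{document}
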